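\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ham}{\mathcal H}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Supp}{\operatorname{Supp}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Periodic subvarieties and $p$-adic Hamiltonians]
{Periodic subvarieties of birational symplectic maps and $p$-adic Hamiltonians.}
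\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $p$-adic Hamiltonian of a birational symplectic map takes only special values on invariant isotropic subvarieties which satisfy a Lefschetz condition. As an application to the Zariski dense orbit conjecture, we prove that a birational map with first dynamical degree $>1$ of an irreducible symplectic manifold of any dimension $\geq 4$ has an algebraic point whose orbit closure has dimension at least $3$ and is not rationally connected.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over $\Qb$, $\sigma$ a holomorphic $2$-form on $X$, and $F:X\dashrightarrow X$ a birational map. A subvariety $Z\subset X$ is \emph{$F$-invariant} if it meets the locus where $F$ is an open immersion and $F$ restricts to a birational map $g:Z\dashrightarrow Z$. It is \emph{periodic} if it is invariant under an iterate of $F$. We write $\lambda_i(F)$ for the dynamical degrees and set $\lambda(F):=\lambda_1(F)$.

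\begin{defn}\label{defn:adm}
Let $Z$ be an $F$-invariant subvariety and $\widetilde Z$ a resolution of $Z$.
\begin{enumerate}
\item $Z$ is \emph{isotropic} if the pull-back of $\sigma$ to $\widetilde Z$ is zero.
\item $Z$ is \emph{admissible} if $1$ is not an eigenvalue of $g^*$ on $H^1_{\rm dR}(\widetilde Z)$ and
$$
L(g):=\sum_i(-1)^i\operatorname{tr}\bigl(g^*\mid H^i(\widetilde Z,\mathcal O_{\widetilde Z})\bigr)\neq 0 .
$$
\end{enumerate}
\end{defn}

If $\widetilde Z$ has no non-zero holomorphic form of positive degree, for instance if $Z$ is rationally connected, then $Z$ is isotropic and admissible.

The Zariski dense orbit conjecture (\cite{ABR}, \cite{MS}) predicts that a dominant rational self-map with no non-constant invariant rational function has a point of $X(\Qb)$ whose orbit is defined and Zariski dense. On an irreducible symplectic manifold, the corresponding statement for complex points is known.

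\begin{thm}[{\cite[Main Theorem]{LB}, cf. \cite{AC}}]\label{thm:LB}
Let $f$ be a birational self-map of a projective irreducible symplectic manifold over $\C$ with $\lambda(f)>1$. Then the orbit of a very general point is Zariski dense.
\end{thm}

Over $\Qb$, countably many periodic subvarieties might contain every point. For birational maps, this was excluded by Xie \cite{Xie1} for surfaces, and by Matsuzawa and Xie \cite{MX} when $\lambda_3<\lambda_1$. The latter condition never holds on an irreducible symplectic manifold of dimension $2n\geq4$, since $\lambda_1=\lambda_{2n-1}$ and the dynamical degrees are log-concave.

The $p$-adic approach (\cite{Am1}, \cite{BGT}) provides a polydisc $U\subset X(\C_p)$ on which an iterate $F$ is the time-one map of an analytic vector field $\xi$. Every periodic subvariety meeting $U$ is then $F$-invariant. What remains is to show that the invariant subvarieties do not contain all algebraic points of $U$ (see \cite[3.3]{Am2}). For divisors this follows from a finiteness theorem, but in higher codimension the invariant subvarieties can be Zariski dense.

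We solve this problem for admissible isotropic subvarieties of any dimension. Assume that $F^*\sigma=\sigma$. Then $\xi$ has a Hamiltonian $\Ham$, that is, an analytic function on $U$ with $d\Ham=\iota_\xi\sigma$. Let $k_0\subset\C_p$ be the completion of the maximal unramified extension of $\Q_p$.

\begin{thm}[Theorem \ref{thm:action}]\label{thm:intro1}
Assume that $b_1(X)=0$. Then there is a finite dimensional $k_0$-subspace $\Pi\subset\C_p$ such that
$$
\Ham(Z\cap U)\subset\Pi
$$
for every admissible isotropic subvariety $Z$. If $\sigma$ is symplectic and $F\ne{\rm id}$, the union of these subvarieties is nowhere dense in $U$. In particular, so is the union of all rationally connected periodic subvarieties.
\end{thm}

The same union may be Zariski dense (Example \ref{ex:dense}). For invariant surfaces which are not isotropic, we count the values of $\Ham$ modulo $\Pi$. This gives our second result.

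\begin{thm}[Theorem \ref{thm:orbit}]\label{thm:intro2}
Let $X$ be a projective irreducible symplectic manifold of dimension $2n\geq 4$ over $\Qb$ and $f$ a birational self-map with $\lambda(f)>1$. Then there is a point $x\in X(\Qb)$ whose orbit is defined, such that each irreducible component $Z$ of the orbit closure satisfies the following.
\begin{enumerate}
\item $\dim Z\geq 3$, and $Z$ is not a divisor.
\item A resolution of $Z$ has a non-zero holomorphic form of positive degree.
\end{enumerate}
\end{thm}

We make no assumption on the deformation type or the Picard number of $X$, and $f$ need not be regular on any model. For $n=2$, (1) says that the orbit is Zariski dense. For $n\geq3$ the theorem falls short of the conjecture. We do not exclude, for example, Lagrangian Calabi--Yau threefolds, or non-isotropic subvarieties of dimension between $3$ and $2n-2$.

The proofs go as follows. The flow line from $x$ to $F(x)$ is a loop in the mapping torus of $F$, and a fixed point of $F$ is another one. As in real symplectic geometry, $\Ham(x)-\Ham(y)$ is the integral of $\sigma$ over a cylinder joining two such loops. If $x$ lies on an admissible isotropic subvariety $Z$, its loop can be moved inside $Z$ to a fixed point without sweeping out any area. The fixed locus has finitely many components, so up to finitely many constants $\Ham(x)$ is a period of $\sigma$. Hyodo--Kato cohomology plays the role of Betti cohomology here, and confines the periods to a finite dimensional $k_0$-space.

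Next, suppose that the orbit closure of $x$ is a non-isotropic surface. If the heights along the orbit grow fast enough, it is birational to a K3 or abelian surface $S$ with the same dynamical degree as $F$. For points $x$ of bounded degree, only finitely many $S$ occur. The class of $\Ham(x)$ modulo $\Pi$ is determined by the corresponding point $z\in S$ and a small amount of discrete data. If the degree of the surface is large, then $z$ has much smaller height than $x$, and there are too few such points $z$.

Amerik and Voisin \cite{AV} used an $\ell$-adic Abel--Jacobi invariant to prove that certain isotropic surfaces are not preperiodic, and Xu \cite{Xu} constructed such an invariant from the transcendental part of $H^2$. Their invariants live on the Albanese variety of the subvariety, whereas ours is attached to an orbit. Amerik, Bogomolov and Rovinsky \cite{ABR} studied orbit closures by $p$-adic linearization at a fixed point. We need no information on periodic points. Our counting argument follows the pattern of Masser's specialization theorem \cite{Mas}. For potential density of rational points on irreducible symplectic manifolds, see \cite{AV}, \cite{HT}, \cite{Go} and \cite{Xu}.

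Section \ref{sect:bir} contains the estimates on divisors and heights. In section \ref{sect:flow}, we set up the flow and its Hamiltonian. In section \ref{sect:action}, we define action integrals and prove Theorem \ref{thm:intro1}. The counting is done in subsection \ref{subsect:count}, and Theorem \ref{thm:intro2} is proved in subsection \ref{subsect:orbit}. The finiteness of the surfaces $S$ is proved in the appendix.

\section{Birational maps of irreducible symplectic manifolds.}\label{sect:bir}

{\bf Notation.}
\begin{enumerate}
\item We fix an embedding $\Qb\subset\C$. Subvarieties are closed and irreducible. $\Ind(F)$ is the indeterminacy locus of a rational map $F$.
\item $h_D$ is a logarithmic Weil height of an $\R$-divisor $D$. We fix a very ample divisor $H$ on $X$ and set $h:=h_H\geq0$.
\item For an irreducible symplectic manifold $X$, $q$ is the Beauville--Bogomolov form. $T(X)$ is the transcendental lattice, and we use the same symbol for abelian surfaces.
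\end{enumerate}

In this section, $X$ and $f$ are as in Theorem \ref{thm:intro2}, and $\sigma$ is the symplectic form.

\subsection{A nef and big divisor.}\label{subsect:omega}

The map $f$ is an isomorphism in codimension one and acts on $H^2(X,\Z)$ by a Hodge isometry \cite{Hu1}. It multiplies $\sigma$ by a root of unity, and $\lambda(f)$ is its spectral radius on $\NS(X)$. We set
$$
\theta_\pm:=\lim_{k\to\infty}\lambda(f)^{-k}(f^{\pm k})^*H,\qquad \omega:=\theta_++\theta_- .
$$
Then $\omega$ belongs to the closed movable cone and $q(\omega)>0$, so $\omega$ is big. By \cite[Thm. 1.2]{MZ}, it is nef on some birational irreducible symplectic manifold. This model is the Proj of a section ring of $X$, so it is defined over $\Qb$. We replace $X$ by this model and choose a very ample divisor $H$ on it. Thus $\omega$ is nef, and
\begin{equation}\label{eq:big}
\omega\sim_\R\varepsilon H+\Delta,\qquad \varepsilon>0,\ \Delta\geq0 .
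\end{equation}

Let $F$ be an iterate of $f$ with $F^*\sigma=\sigma$. We set
$$
\Lambda:=\lambda(F),\quad \kappa:=\Lambda+\Lambda^{-1}>2,\quad
W_0:=\Supp\Delta\cup\Ind(F)\cup\Ind(F^{-1}).
$$
Let $\pi_0:\widetilde X\to X$ be a resolution which is an isomorphism outside $W_0$ and for which $\pi_\pm:=F^{\pm1}\circ\pi_0$ are morphisms. Since $F^*\omega+(F^{-1})^*\omega=\kappa\omega$ and $\operatorname{Pic}(X)=\NS(X)$, we have
\begin{equation}\label{eq:E}
\pi_+^*\omega+\pi_-^*\omega+E\sim_\R\kappa\,\pi_0^*\omega
\end{equation}
with $E$ exceptional for $\pi_0$. As $-E$ is $\pi_0$-nef, the negativity lemma gives $E\geq0$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item There is a constant $C_1$ with the following property. If $x\in X(\Qb)$ and $F^k(x)\notin W_0$ for all $k\in\Z$, then
$h_\omega(F^k(x))\leq C_1\Lambda^{|k|}(h(x)+1)$ for all $k\in\Z$.
\item Every $F$-invariant prime divisor is contained in $W_0$.
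\item For each $e$, the $F$-invariant surfaces of degree at most $e$ are not Zariski dense in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:big}, \eqref{eq:E} and $\kappa>2$, there is a constant $C$, independent of $x$, such that $a_k:=h_\omega(F^k(x))+C$ satisfies $a_k\geq0$ and $a_{k+1}+a_{k-1}\leq\kappa a_k$. The second inequality reads
$$
a_{k+1}-\Lambda^{-1}a_k\leq\Lambda(a_k-\Lambda^{-1}a_{k-1}).
$$
Hence $a_k\leq\Lambda^ka_0/(1-\Lambda^{-2})$ for $k\geq0$, and similarly for $k\leq0$. Finally $a_0=O(h(x)+1)$.

(2) The class of such a divisor $D$ is fixed by $F^*$, so $q(\omega,D)=0$. We have $q(H,D)>0$, and distinct prime divisors pair non-negatively \cite[Prop. 4.2]{Bo}. By \eqref{eq:big}, $D\subset\Supp\Delta$.

(3) These surfaces form a constructible subset of a finite union of Chow varieties. If they were dense, the complex points of this subset would give invariant surfaces covering a dense open subset of $X_\C$. This contradicts Theorem \ref{thm:LB}.
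\end{proof}

\subsection{Growth of heights.}

Let $\mu$ be the largest of the ratios $\lambda_i(F)/\lambda_{i-1}(F)$ which are smaller than $\Lambda$. Xie \cite{Xie2} proved that, for $0<\zeta<1$ and $m\gg0$, the divisor
\begin{equation}\label{eq:Xie}
(F^{2m})^*H+(\Lambda\mu)^mH-(\zeta\Lambda)^m(F^m)^*H
\end{equation}
is big on a model resolving $F^m$ and $F^{2m}$. The following lemma is contained in the proof of \cite[Thm. 3.1]{MX}. We recall the argument.

\begin{lem}\label{lem:growth}
Let $1\leq\Lambda_0<\Lambda$. There are an integer $m>0$ and a proper closed subset $W_1\subset X$ with the following property. Let $B$ be an irreducible curve which is a complete intersection of members of $|H|$ and is disjoint from $\Ind(F^m)$. If $x\in B(\Qb)$ has sufficiently large height, and its forward orbit is defined and avoids $W_1$, then
$$
\limsup_{k\to\infty}h(F^k(x))^{1/k}>\Lambda_0 .
$$
\end{lem}

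\begin{proof}
We choose $\zeta<1$ with $\zeta^2\Lambda>\Lambda_0$ and $\mu<\zeta^3\Lambda$, and set $a:=(\zeta^2\Lambda)^m$, $b:=(\mu/\zeta^2)^m$. For $m\gg0$, \eqref{eq:Xie} is big and
$$
1+b<a+b\leq(\zeta\Lambda)^m\leq((F^m)^*H\cdot H^{2n-1})/(H^{2n}).
$$
We set $u_k:=h(F^{mk}(x))$. Since $ab=(\Lambda\mu)^m$, bigness gives $W_1$ and $C>0$ such that
$$
u_{k+2}-bu_{k+1}\geq a(u_{k+1}-bu_k)-C
$$
whenever the orbit avoids $W_1$. On $B$, the ratio $u_1/u_0$ tends to the ratio of the degrees as $u_0\to\infty$. So $u_1-bu_0\geq u_0>C/(a-1)$ for large $u_0$, and then $u_k$ grows at least like $a^k$.
\end{proof}

If the orbit of $x$ is dense in an invariant subvariety $Z$, then by \cite[Prop. 3.11]{JSXZ}
\begin{equation}\label{eq:upper}
\limsup_{k\to\infty}h(F^k(x))^{1/k}\leq\lambda(F|_Z).
\end{equation}

\subsection{Invariant surfaces.}\label{subsect:surf}

Let $Z\not\subset W_0$ be an $F$-invariant surface such that $g=F|_Z$ has $\lambda(g)>1$. Then $Z$ is rational, or birational to an Enriques, K3 or abelian surface (\cite{Ca}, \cite{DF}).

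\begin{lem}\label{lem:adm}
$Z$ is admissible for $F$ or for $F^2$. If $Z$ is not isotropic, it is admissible for $F$.
\end{lem}

\begin{proof}
The rational and Enriques cases are clear. In the abelian case, the eigenvalues $\alpha,\beta$ of $g^*$ on $H^{0,1}$ satisfy $|\alpha|>1>|\beta|$, and $L(g)=(1-\alpha)(1-\beta)$. In the K3 case, $L(g)=1+\nu$, where $\nu$ is the eigenvalue on $H^{0,2}$. If $\nu=-1$, then $L(g^2)=2$. If $Z$ is not isotropic, then $\nu=1$.
\end{proof}

Assume now that $Z$ is not isotropic. Its minimal model $S$ is a K3 or abelian surface, and $g$ is an automorphism of $S$. We have a birational map $\varphi:S\dashrightarrow Z$ with $\varphi\circ g=F\circ\varphi$. We fix a non-zero $2$-form $\sigma_S$, an ample divisor $A$, and non-zero nef classes $\eta_\pm$ on $S$ with $g^*\eta_\pm=\lambda(g)^{\pm1}\eta_\pm$. We define $c(\varphi)\in\Qb^\times$ by
$$
\varphi^*\sigma=c(\varphi)\sigma_S .
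$$
We regard $\varphi^*\omega$ and $\varphi^*H$ as elements of the direct limit of $\NS(S')_\R$ over the blow-ups $S'$ of $S$. The automorphism $g$ acts on this limit by an isometry.

\begin{lem}\label{lem:class}
We have $\lambda(g)\leq\Lambda$. If $\lambda(g)=\Lambda$, then $\varphi^*\omega=c_+\eta_++c_-\eta_-$ with $c_\pm>0$.
\end{lem}

\begin{proof}
The class $M:=\varphi^*\omega$ is nef and big. By \eqref{eq:E},
$$
g^*M+(g^{-1})^*M+E_S=\kappa M
$$
with $E_S$ effective. Intersecting with $\eta_+$, we get $\lambda(g)+\lambda(g)^{-1}\leq\kappa$.

Assume that $\lambda(g)=\Lambda$, and write $M=c_+\eta_++c_-\eta_-+N$ with $(N\cdot\eta_\pm)=0$. Then $E_S=\kappa N-g^*N-(g^{-1})^*N$. The orthogonal complement of $\eta_\pm$ is negative definite, so
$$
0\leq(M\cdot E_S)=\kappa(N^2)-2(N\cdot g^*N)\leq(\kappa-2)(N^2).
$$
Hence $N=0$. Since $M$ is big, $c_\pm>0$.
\end{proof}

In the rest of this subsection, we assume that $\lambda(g)=\Lambda$ and set
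$$
\delta(\varphi):=c_+c_- .
$$
Neither $c(\varphi)$ nor $\delta(\varphi)$ changes if we replace $\varphi$ by $\varphi\circ g^k$.

\begin{lem}\label{lem:degree}
We fix $(S,g)$. Then $(H^2\cdot Z)=O(\delta(\varphi))$. Moreover, the number of values of $c(\varphi)$ with $\delta(\varphi)\leq t$ is bounded by a polynomial in $t$.
\end{lem}

\begin{proof}
By \eqref{eq:big}, $\varphi^*\omega-\varepsilon\varphi^*H$ is effective. Hence $\varepsilon^2(H^2\cdot Z)\leq((\varphi^*\omega)^2)=2\delta(\varphi)(\eta_+\cdot\eta_-)$.

For the second claim, we compose $\varphi$ with a power of $g$ so that $c_\pm=O(\sqrt t)$. Then $(\varphi^*H\cdot A)=O(\sqrt t)$. Consider the homomorphism $H^2(X,\Z)\to H^2(S,\Z)$ induced by the graph of $\varphi$. If $\beta$ is a small real $(1,1)$-class, then $H\pm\beta$ are K\"ahler classes. Their images are pseudo-effective and have $A$-degree $O(\sqrt t)$, so the image of $\beta$ has norm $O(\sqrt t)$. We also have
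$$
|c(\varphi)|^2\int_S\sigma_S\wedge\bar\sigma_S=\int_Z\sigma\wedge\bar\sigma=O((H^2\cdot Z))=O(t).
$$
Thus this integral homomorphism has norm $O(\sqrt t)$. It determines $c(\varphi)$.
\end{proof}

We use the canonical heights of Silverman \cite{Si} and Kawaguchi \cite{Ka}:
$$
\hat h_\pm(z):=\lim_{k\to\infty}\Lambda^{-k}h_{\eta_\pm}(g^{\pm k}(z))\geq0,\qquad
\hat h_\pm\circ g=\Lambda^{\pm1}\hat h_\pm .
$$
Outside the finitely many periodic curves, $h_A=O(\hat h_++\hat h_-+1)$. Let $z$ be a point with Zariski dense orbit, and set $\rho(z):=\hat h_+(z)\hat h_-(z)$. By Northcott's theorem, $\rho(z)>0$. Hence some point $z'=g^k(z)$, $k\in\Z$, satisfies
\begin{equation}\label{eq:balanced}
h_A(z')=O\bigl(\sqrt{\rho(z)}+1\bigr).
\end{equation}
Using Northcott's theorem again, we see that $\rho$ has a positive lower bound on such points of bounded degree.

\begin{lem}\label{lem:Masser}
Let $x$ be as in Lemma \ref{lem:basic} (1). Let $z\in S(\Qb)$ be a point with $\varphi(g^k(z))=F^k(x)$ for all but finitely many $k\in\Z$. Then
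$$
\delta(\varphi)\rho(z)\leq C_1^2(h(x)+1)^2 .
$$
\end{lem}

\begin{proof}
By Lemma \ref{lem:class}, $h_\omega\circ\varphi=c_+h_{\eta_+}+c_-h_{\eta_-}+o(h_A)+O(1)$. Since $h_A(g^k(z))=O(\Lambda^{|k|})$, we get
$$
c_\pm\hat h_\pm(z)=\lim_{k\to\infty}\Lambda^{-k}h_\omega(F^{\pm k}(x))\leq C_1(h(x)+1).\qedhere
$$
\end{proof}

\section{$p$-adic flows and Hamiltonians.}\label{sect:flow}

In this section and the next, $X$ is any smooth projective variety over $\Qb$.

\subsection{The flow.}

\begin{prop}[{\cite{Am1}, \cite{BGT}}]\label{prop:disc}
Let $f$ be a birational self-map of $X$, and $X^\circ$ a dense open subset on which $f$ is an open immersion. Then there are an odd prime $p$, an embedding $\Qb\subset\C_p$, an iterate $F$ of $f$, and an open immersion of the closed unit polydisc $\mathbb B$ into $X^{\rm an}$, defined over a finite extension of $\Q_p$, with the following properties.
\begin{enumerate}
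\item The $f$-orbits of the points of $\mathbb B$ stay in $X^\circ$.
\item $F$ maps $\mathbb B$ to itself by integral power series which are congruent to the identity modulo $p^2$.
\end{enumerate}
\end{prop}

Both properties hold for the iterates of $F$ as well. The operator $\xi:=\log F^*$ is a derivation of $\mathcal O(\mathbb B)$ of norm at most $|p|^2$. Hence $\Phi_t:=\exp(t\xi)$ converges for $|t|\leq|p|^{-1/2}$ and moves points by at most $|p|^{3/2}$. We have $\Phi_k=F^k$ for $k\in\Z$ (cf. \cite{Po}).

Let $U\subset\mathbb B$ be the closed polydisc of radius $|p|$ around the origin, and $D$ the closed unit disc. We regard both as dagger spaces over $\C_p$, that is, we equip them with overconvergent functions. We also write $U$ for its set of $\C_p$-points. For $x\in U$, we have a morphism
$$
\gamma_x:D\to U,\qquad t\mapsto\Phi_t(x).
$$

\begin{lem}\label{lem:flow}
\begin{enumerate}
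\item For $x\in U$, the Zariski closure $Z_x$ of the forward $F$-orbit of $x$ is irreducible and contains $\gamma_x(D)$. A proper closed subset of $Z_x$ contains $\gamma_x(t)$ for only finitely many $t$.
\item A periodic subvariety which meets $U$ is $F$-invariant.
\item Let $W\subset X$ be a proper closed subset. There is a non-empty open subset $U'\subset U$ such that $F^k(x)\notin W$ for all $x\in U'$ and $k\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
A non-zero analytic function on $D$ has finitely many zeros. This gives (1) and (2). For (3), take $y\in U\setminus W$. The set $\gamma_y^{-1}(W)$ is finite, so it is disjoint from a coset $s+\Z_p\subset D$. Thus $x=\Phi_s(y)$ satisfies $\gamma_x(\Z_p)\cap W=\emptyset$. This condition on $x$ is open, because $\Z_p$ is compact.
\end{proof}

\subsection{The Hamiltonian.}

Let $\sigma$ be a holomorphic $2$-form on $X$ with $F^*\sigma=\sigma$. Then $\Phi_t^*\sigma=\sigma$ for $t\in\Z$, hence for all $t$. Since $\sigma$ is closed, $\iota_\xi\sigma$ is closed. By the Poincar\'e lemma on the open unit polydisc, there are a function $\Ham$ and a $1$-form $\alpha$ on $U$ with
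$$
d\Ham=\iota_\xi\sigma,\qquad\Ham(0)=0,\qquad d\alpha=\sigma .
$$
The function $\Ham$ is constant along the flow. If $\sigma$ is symplectic and $F\neq{\rm id}$, then $\Ham$ is not constant on $U$. We set
$$
G:=\int_0^1\Phi_t^*(\iota_\xi\alpha+\Ham)\,dt ,
$$
where the power series in $t$ is integrated term by term. By Cartan's formula,
\begin{equation}\label{eq:generating}
dG=F^*\alpha-\alpha,\qquad G(x)-\int_0^1\gamma_x^*\alpha=\Ham(x).
\end{equation}

\section{Action integrals.}\label{sect:action}

\subsection{A rational structure on de Rham cohomology.}

\begin{thm}[{\cite[1.1 and sect. 4]{CN}}]\label{thm:HK}
There is a functor $R\Gamma_{\rm HK}$ from smooth dagger varieties over $\C_p$ to the derived $\infty$-category of topological $\Q_p^{\rm nr}$-vector spaces, with a natural quasi-isomorphism
$$
R\Gamma_{\rm HK}(Y)\widehat\otimes_{\Q_p^{\rm nr}}\C_p\simeq R\Gamma_{\rm dR}(Y).
$$
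The cohomology groups are finite dimensional if $Y$ is affinoid or proper.
\end{thm}

We only use smooth projective varieties and closed polydiscs. Consider a finite diagram of such spaces and the homotopy limit of their de Rham complexes. By Theorem \ref{thm:HK}, its cohomology has a $k_0$-structure, and morphisms of diagrams preserve it. We call a vector or a linear map \emph{rational} if it is defined over $k_0$. The class $1\in H^0_{\rm dR}$ is rational.

\subsection{Correspondences and loops.}

By a \emph{correspondence} $\mathbf Y$ we mean a pair of morphisms $a,b:Y_1\to Y_0$, where each $Y_i$ is a connected smooth projective variety or a closed polydisc. A morphism of correspondences is a pair of maps commuting with $a$ and $b$. We define $H^*(\mathbf Y)$ as the cohomology of the fiber of
$$
b^*-a^*:R\Gamma_{\rm dR}(Y_0)\to R\Gamma_{\rm dR}(Y_1).
$$
On pairs of global forms, the differential is $d(u,v)=(du,\,b^*u-a^*u-dv)$.

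Let $\mathbf D$ be the correspondence $D\rightrightarrows D$ with $a(t)=t$ and $b(t)=t+1$. Then $H^2(\mathbf D)=0$, and we have a rational isomorphism
\begin{equation}\label{eq:H1}
H^1(\mathbf D)\cong\C_p,\qquad(u,v)\mapsto v(0)-\int_0^1u .
\end{equation}

\begin{defn}
\begin{enumerate}
\item A \emph{loop} of $\mathbf Y$ is a morphism $\mathbf D\to\mathbf Y$.
\item A \emph{fixed point} is a point $o\in Y_1$ with $a(o)=b(o)$. We regard it as a constant loop.
\item Two loops are \emph{homologous} if they induce the same map $H^1(\mathbf Y)\to\C_p$.
\item An \emph{invariant form} is a closed $2$-form $s$ on $Y_0$ with $a^*s=b^*s$.
\end{enumerate}
\end{defn}

If $b^*-a^*$ is injective on $H^1_{\rm dR}(Y_0)$, then $H^1(\mathbf Y)$ is spanned by $(0,1)$, and all loops are homologous. If $Y_1=Y_0$ and $a=b={\rm id}$, then $H^1(\mathbf Y)=H^1_{\rm dR}(Y_0)\oplus H^0_{\rm dR}(Y_0)$, functorially in $Y_0$. In this case all constant loops are homologous.

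Let $\gamma,\gamma'$ be homologous loops. Then the image of $H^1(\mathbf Y)$ in $H^1(\mathbf D)^{\oplus2}$ is the diagonal. So the relative cohomology of $\gamma\sqcup\gamma':\mathbf D\sqcup\mathbf D\to\mathbf Y$ fits in a rational exact sequence
\begin{equation}\label{eq:relative}
0\to\C_p\to H^2(\mathbf Y;\gamma,\gamma')\to H^2(\mathbf Y)\to0 .
\end{equation}
Let $s$ be an invariant form. The pull-back of the cocycle $(s,0)$ to $\mathbf D$ is identically zero, since $\dim D=1$. Hence it defines a class $[s]\in H^2(\mathbf Y;\gamma,\gamma')$, compatible with pull-backs. If $(s,0)=d(u,v)$, then $[s]\in\C_p$. We normalize the first map of \eqref{eq:relative} so that in this case
\begin{equation}\label{eq:exact}
[s]=\gamma^*(u,v)-{\gamma'}^*(u,v)
\end{equation}
under the identification \eqref{eq:H1}.

\begin{defn}
We set
\begin{align*}
\Pi_{\mathbf Y}(s)&:=\{\ell(s)\mid \ell:H^2(\mathbf Y)\to\C_p\text{ is a rational linear form}\},\\
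I_{\mathbf Y}(s;\gamma,\gamma')&:=\{r([s])\mid r:H^2(\mathbf Y;\gamma,\gamma')\to\C_p\text{ is a rational retraction}\}.
\end{align*}
\end{defn}

Thus $\Pi_{\mathbf Y}(s)$ is a finite dimensional $k_0$-subspace of $\C_p$, and $I_{\mathbf Y}(s;\gamma,\gamma')$ is a coset of it. They are the analogues of the group of periods of $s$, and of the integrals of $s$ over the chains bounded by $\gamma-\gamma'$.

\begin{lem}\label{lem:I}
\begin{enumerate}
\item For $c\in\C_p$, we have $I_{\mathbf Y}(cs;\gamma,\gamma')=cI_{\mathbf Y}(s;\gamma,\gamma')$ and $\Pi_{\mathbf Y}(cs)=c\Pi_{\mathbf Y}(s)$.
\item Let $\psi:\mathbf Y'\to\mathbf Y$ be a morphism and $\gamma,\gamma'$ homologous loops of $\mathbf Y'$. Then
$$
I_{\mathbf Y'}(\psi^*s;\gamma,\gamma')\subset I_{\mathbf Y}(s;\psi\gamma,\psi\gamma'),\qquad
\Pi_{\mathbf Y'}(\psi^*s)\subset\Pi_{\mathbf Y}(s).
$$
The second inclusion is an equality if $\psi^*$ is injective on $H^2(\mathbf Y)$.
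\item For three homologous loops, $I_{\mathbf Y}(s;\gamma,\gamma'')=I_{\mathbf Y}(s;\gamma,\gamma')+I_{\mathbf Y}(s;\gamma',\gamma'')$.
\item Assume that $Y_0$ and $Y_1$ are projective. If $o,o'$ lie on the same irreducible component of the fixed locus, then they are homologous and $I_{\mathbf Y}(s;o,o')=\Pi_{\mathbf Y}(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) is clear.

(2) The map $\psi^*$ is a rational morphism between the sequences \eqref{eq:relative}, and it is the identity on $\C_p$. We compose it with a retraction or a linear form. If $\psi^*$ is injective, every rational linear form arises in this way.

(3) The cohomology relative to the three loops is an extension of $H^2(\mathbf Y)$ by $\C_p^3/\C_p$. A rational retraction onto $\C_p^3/\C_p$ induces a rational retraction for each pair of loops. If it sends $[s]$ to $(e,e',e'')$, the three values are $e-e''$, $e-e'$ and $e'-e''$.

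(4) Take a connected smooth projective curve $B$ with a map to the fixed locus whose image contains $o$ and $o'$. The pull-back of $s$ to $B$ is zero. Applying (1) and (2) to $({\rm id},{\rm id}):B\rightrightarrows B$, we get $0\in I_{\mathbf Y}(s;o,o')$.
\end{proof}

\subsection{Values of $\Ham$ on isotropic subvarieties.}\label{subsect:isotropic}

We keep the notation of section \ref{sect:flow} and assume that $b_1(X)=0$. Let $a:\Gamma\to X$ be a resolution of $F$ which is an isomorphism outside $\Ind(F)$, and set $b:=F\circ a$. We denote this correspondence over $\C_p$ by $\mathbf X$. All its loops are homologous, and $\sigma$ is an invariant form. The correspondence $\mathbf U=({\rm id},F):U\rightrightarrows U$ maps to $\mathbf X$, and each $\gamma_x$ is a loop of $\mathbf U$.

\begin{prop}\label{prop:Pi}
There is a finite dimensional $k_0$-subspace $\Pi\subset\C_p$ containing $\Pi_{\mathbf X}(\sigma)$ such that
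$$
I_{\mathbf X}(\sigma;\gamma_x,o)\subset\Ham(x)+\Pi
$$
for all $x\in U$ and all fixed points $o$ of $\mathbf X$.
\end{prop}

\begin{proof}
On $\mathbf U$ we have $(\sigma,0)=d(\alpha,G)$. By \eqref{eq:generating}, \eqref{eq:exact} and Lemma \ref{lem:I} (2), we get $\Ham(x)\in I_{\mathbf X}(\sigma;\gamma_x,\gamma_0)$. We choose a point $o_i$ on each irreducible component of the fixed locus. Let $\Pi$ be the span of $\Pi_{\mathbf X}(\sigma)$ and the cosets $I_{\mathbf X}(\sigma;o_i,\gamma_0)$. If $o$ is on the $i$-th component, Lemma \ref{lem:I} (3) and (4) give
$$
\Ham(x)\in I_{\mathbf X}(\sigma;\gamma_x,o)+\Pi_{\mathbf X}(\sigma)+I_{\mathbf X}(\sigma;o_i,\gamma_0).\qedhere
$$
\end{proof}

Let $Z$ be an $F$-invariant subvariety. A \emph{model} of $Z$ is a correspondence $\mathbf Z=(a,b:Z_1\to Z_0)$ with a morphism $\psi:\mathbf Z\to\mathbf X$, such that $Z_0\to Z$ is a resolution and $a,b$ are birational. Models exist, and we can take $Z_0$ to dominate any given resolution.

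\begin{lem}\label{lem:model}
Let $\mathbf Z$ be a model of $Z$.
\begin{enumerate}
\item There is a dense open subset $Z^\circ\subset Z$ such that $\gamma_x$ lifts to a loop of $\mathbf Z$ whenever $x\in Z\cap U$ and $\gamma_x(D)$ meets $Z^\circ$.
\item If $Z$ is admissible, then all loops of $\mathbf Z$ are homologous, and $\mathbf Z$ has a fixed point.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Both $Z_0\to Z$ and the composite $Z_1\xrightarrow{a}Z_0\to Z$ are blow-ups of ideal sheaves. Let $Z^\circ$ be the complement of their zero loci. By Lemma \ref{lem:flow}, $\gamma_x$ maps $D$ to $Z$. The two ideals pull back to non-zero, hence invertible, ideals on $D$. So $\gamma_x$ has unique lifts to $Z_0$ and $Z_1$. By uniqueness, they commute with $a$ and $b$.

(2) The first claim follows from the condition on $H^1$. The second is the holomorphic Lefschetz theorem \cite{AB}, applied to a correspondence. Indeed, let $r=\dim Z$, and let $\tau\in H^r(Z_0\times Z_0,{\rm pr}_1^*K_{Z_0})$ be the class of the diagonal. By the K\"unneth formula and Serre duality, the trace of $(a,b)^*\tau\in H^r(Z_1,K_{Z_1})$ is $\pm L(g)$. The class $\tau$ vanishes on the complement of the diagonal. Since $L(g)\neq0$, the image of $Z_1$ meets the diagonal.
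\end{proof}

\begin{thm}\label{thm:action}
Let $\Pi$ be as in Proposition \ref{prop:Pi}. Then $\Ham(Z\cap U)\subset\Pi$ for every admissible isotropic subvariety $Z$. If $\sigma$ is symplectic and $F\neq{\rm id}$, the union of these subvarieties is nowhere dense in $U$. This union contains every rationally connected periodic subvariety which meets $U$.
\end{thm}

\begin{proof}
We take a model $\mathbf Z$ of $Z$ and a fixed point $o$ of $\mathbf Z$. For $x\in Z^\circ\cap U$, let $\gamma$ be the lift of $\gamma_x$. Since $\psi^*\sigma=0$, Lemma \ref{lem:I} and Proposition \ref{prop:Pi} give
$$
\{0\}=I_{\mathbf Z}(\psi^*\sigma;\gamma,o)\subset I_{\mathbf X}(\sigma;\gamma_x,\psi(o))\subset\Ham(x)+\Pi .
$$
So $\Ham(x)\in\Pi$. The set $Z^\circ\cap U$ is dense in $Z\cap U$, and $\Pi$ is closed because $k_0$ is complete. This proves the first claim.

Since $\C_p$ has infinite dimension over $k_0$, $\Pi$ has empty interior. A non-constant analytic function on $U$ is an open map. Hence $\Ham^{-1}(\Pi)$ is closed and nowhere dense. The last claim follows from Lemma \ref{lem:flow} (2).
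\end{proof}

\begin{ex}\label{ex:dense}
Let $S$ be the K3 cover of a very general Enriques surface, with covering involution $\iota$. There is a symplectic automorphism $g$ of $S$ which commutes with $\iota$ and has $\lambda(g)>1$. In $X=\operatorname{Hilb}^2(S)$, let $Z_k$ be the closure of the set of pairs $\{s,\iota g^k(s)\}$. These surfaces are Lagrangian. They are invariant and admissible for every iterate of the automorphism induced by $g$. Their union is Zariski dense, since a very general $g$-orbit is dense in $S$.
\end{ex}

\section{Orbit closures of algebraic points.}\label{sect:orbit}

Let $X$ and $f$ be as in Theorem \ref{thm:intro2}. We pass to the model of subsection \ref{subsect:omega}, and apply Proposition \ref{prop:disc} to an open subset $X^\circ$ which is common to the two models. We may assume that $F^*\sigma=\sigma$. The Hamiltonian of $F^2$ is $2\Ham$. We enlarge $\Pi$ so that Theorem \ref{thm:action} applies to both $F$ and $F^2$.

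\subsection{Values of $\Ham$ on non-isotropic surfaces.}\label{subsect:count}

Let $K$ be a number field over which $X$ and $F$ are defined, and let $d\geq1$. Let $\Sigma$ be the set of points $x\in U\cap X(\Qb)$ with the following properties.
\begin{enumerate}
\item $[K(x):K]\leq d$, and $F^k(x)\notin W_0$ for all $k\in\Z$.
\item $Z_x$ is a non-isotropic surface with $\lambda(F|_{Z_x})=\Lambda$.
\end{enumerate}

\begin{prop}\label{prop:count}
There is a proper closed subset $W_2\subset X$ such that, as $T\to\infty$,
$$
\#\{\Ham(x)\bmod\Pi\mid x\in\Sigma\setminus W_2,\ h(x)\leq T\}=O(e^{T/2}).
$$
\end{prop}

\begin{proof}
The surface $Z_x$ is defined over $K(x)$. By Lemma \ref{lem:finite} in the appendix, it suffices to fix one pair $(S,g)$ and to treat the points $x$ for which there is an equivariant birational map $\varphi:S\dashrightarrow Z_x$ over a number field of bounded degree. By Lemma \ref{lem:flow} (1), $\varphi^{-1}$ is an open immersion near $F^k(x)$ for all but finitely many $k\in\Z$. Hence there is a point $z\in S(\Qb)$ of bounded degree with $\varphi(g^k(z))=F^k(x)$ for these $k$. Its orbit is dense. Replacing $(\varphi,z)$ by $(\varphi\circ g^{-k},g^k(z))$, we may assume that $z$ itself satisfies \eqref{eq:balanced}.

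Let $\mathbf S$ be the correspondence $({\rm id},g):S\rightrightarrows S$. Since $g^*\sigma_S=\sigma_S$, the form $\sigma_S$ is invariant. We take a model $\psi:\mathbf Z\to\mathbf X$ of $Z_x$ such that $\varphi^{-1}$ induces a morphism $\chi:\mathbf Z\to\mathbf S$. Then
$$
\psi^*\sigma=c\,\chi^*\sigma_S,\qquad c:=c(\varphi).
$$
By Lemmas \ref{lem:adm} and \ref{lem:model}, $\mathbf Z$ has a fixed point $o$, and $\gamma_x$ lifts to a loop $\gamma$ of $\mathbf Z$. Let $Y$ be an irreducible component of the fixed locus of $g$ which contains $\chi(o)$.

We claim that $(z,c,Y)$ determines $\Ham(x)$ modulo $\Pi$. Take $e\in I_{\mathbf Z}(\chi^*\sigma_S;\gamma,o)$. By Lemma \ref{lem:I} and Proposition \ref{prop:Pi},
\begin{equation}\label{eq:e}
ce\in\Ham(x)+\Pi,\qquad e\in I_{\mathbf S}(\sigma_S;\chi\gamma,\chi(o)).
\end{equation}
The loop $\chi\gamma$ sends $k$ to $g^k(z)$ for infinitely many integers $k$, so it depends only on $z$. By Lemma \ref{lem:I} (3) and (4), the last coset in \eqref{eq:e} depends only on $z$ and $Y$. It remains to see that $c\Pi_{\mathbf S}(\sigma_S)\subset\Pi$. Since $g^*-1$ is bijective on $H^1_{\rm dR}(S)$, the space $H^2(\mathbf S)$ injects into $H^2_{\rm dR}(S)$, and hence into $H^2_{\rm dR}(Z_0)$. So $\chi^*$ is injective on $H^2(\mathbf S)$, and Lemma \ref{lem:I} (2) gives
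$$
c\Pi_{\mathbf S}(\sigma_S)=c\Pi_{\mathbf Z}(\chi^*\sigma_S)=\Pi_{\mathbf Z}(\psi^*\sigma)\subset\Pi_{\mathbf X}(\sigma)\subset\Pi .
$$
This proves the claim.

We now count the triples with $h(x)\leq T$. There are finitely many $Y$. Since $\rho(z)$ has a positive lower bound, Lemma \ref{lem:Masser} gives $\delta(\varphi)=O((T+1)^2)$. By Lemma \ref{lem:degree}, the number of values of $c$ is bounded by a polynomial in $T$. By Lemma \ref{lem:Masser} and \eqref{eq:balanced},
$$
h_A(z)\leq C_2\left(\frac{T+1}{\sqrt{\delta(\varphi)}}+1\right).
$$
The number of points of $S$ of the given bounded degree and of height at most $t$ is at most $e^{C_3(t+1)}$. Here $C_2$ and $C_3$ do not depend on $x$. We set $\delta_0:=(3C_2C_3)^2$. Then the points $x$ with $\delta(\varphi)>\delta_0$ give $O(e^{T/3})$ points $z$, and hence $O(e^{T/2})$ triples.

The surfaces with $\delta(\varphi)\leq\delta_0$ have bounded degree by Lemma \ref{lem:degree}. By Lemma \ref{lem:basic} (3), they lie in a proper closed subset $W_2$.
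\end{proof}

\subsection{Existence of large orbit closures.}\label{subsect:orbit}

\begin{thm}\label{thm:orbit}
There is a point $x\in X(\Qb)$ whose $f$-orbit is defined, such that each irreducible component of the orbit closure has dimension at least $3$, is not a divisor, and has a non-zero holomorphic form of positive degree on its resolution.
\end{thm}

\begin{proof}
For $x\in U$, the components of the closure of the $f$-orbit are the images of $Z_x$ under iterates of $f$. They are birational to $Z_x$, so it suffices to treat $Z_x$.

Consider the automorphisms of K3 and abelian surfaces with dynamical degree at most $\Lambda$. Their characteristic polynomials on $H^2$ have bounded degree and bounded roots, so there are finitely many. Hence there is $1\leq\Lambda_0<\Lambda$ such that no such automorphism has dynamical degree in $(\Lambda_0,\Lambda)$. Let $m$ and $W_1$ be as in Lemma \ref{lem:growth}, and let $U'$ be as in Lemma \ref{lem:flow} (3) for $W=W_0\cup W_1$.

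Let $\pi:X\to\mathbb P^{2n}$ be a finite morphism defined by a subsystem of $|H|$, and set $d:=\deg\pi$. We choose $x_0\in U'\cap X(\Qb)$ such that $\pi$ is \'etale at $x_0$, $d\Ham(x_0)\neq0$, and
$$
t_0:=\pi(x_0)\in\mathbb A^{2n}\setminus\pi(\Ind(F^m)).
$$
Let $K$ be a number field over which $X$, $F$, $\pi$ and $x_0$ are defined, and $K_{\mathfrak p}$ its closure in $\C_p$. Enlarging $K$, we may assume that $\Ham$ is defined over $K_{\mathfrak p}$ and that the ramification index of $K_{\mathfrak p}$ exceeds $\dim_{k_0}\Pi$. Then $K_{\mathfrak p}\not\subset\Pi$. So there is a non-zero $\Q_p$-linear map $\ell:K_{\mathfrak p}\to\Q_p$ which vanishes on $K_{\mathfrak p}\cap\Pi$. Let $W_2$ be given by Proposition \ref{prop:count} for $K$ and $d$.

For $v\in K^{2n}\setminus\{0\}$, let $B\subset X$ be the inverse image of the line through $t_0$ with direction $v$. If the direction is general, then $B$ is disjoint from $\Ind(F^m)$ and is not contained in $W_2$. It is also irreducible. Indeed, the composite $X\dashrightarrow\mathbb P^{2n-1}$ of $\pi$ with the projection from $t_0$ has a section in its smooth locus after we blow up $x_0$, so its generic fiber is geometrically irreducible.

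For small $j\in\Z_p$, let $x_j\in U'$ be the point near $x_0$ with $\pi(x_j)=t_0+jv$. It is defined over $K_{\mathfrak p}$. For a general direction, the derivative of $j\mapsto\Ham(x_j)$ at $0$ is non-zero. Multiplying $v$ by an element of $K$, we may assume that $\ell$ does not vanish on this derivative. Then $j\mapsto\ell(\Ham(x_j))$ is injective on $p^e\Z_p$ for some $e$. Therefore
\begin{equation}\label{eq:distinct}
\text{the classes }\Ham(x_j)\bmod\Pi\quad(j\in p^e\Z_{>0})\text{ are distinct.}
\end{equation}
For these $j$, the point $x_j$ is algebraic, $[K(x_j):K]\leq d$, and $h(x_j)\leq\log j+O(1)$. By Northcott's theorem, $h(x_j)\to\infty$.

After discarding finitely many $j$, we have $x_j\notin W_2$ and $\Ham(x_j)\notin\Pi$. By Lemma \ref{lem:growth} and \eqref{eq:upper}, we may also assume that $\lambda(F|_{Z_{x_j}})>\Lambda_0$. In particular $\dim Z_{x_j}\geq2$. By Lemma \ref{lem:basic} (2), $Z_{x_j}$ is not a divisor. By Theorem \ref{thm:action}, a resolution of $Z_{x_j}$ has a non-zero holomorphic form of positive degree.

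Suppose that $Z_{x_j}$ is a surface. By Lemma \ref{lem:adm} and Theorem \ref{thm:action}, it is not isotropic. By Lemma \ref{lem:class} and the choice of $\Lambda_0$, its dynamical degree is $\Lambda$. Thus $x_j\in\Sigma\setminus W_2$. By Proposition \ref{prop:count} and \eqref{eq:distinct}, this happens for only $O(\sqrt J)$ values $j\leq J$. Since there are $\lfloor J/p^e\rfloor$ values in all, $\dim Z_{x_j}\geq3$ for infinitely many $j$.
\end{proof}

\begin{cor}
If $\dim X=4$, then $f$ has an algebraic point with Zariski dense orbit. In particular, rational points are potentially dense on $X$.
\end{cor}

\section{Appendix}\label{sect:appendix}

We prove the finiteness statement used in Proposition \ref{prop:count}. Deducing such statements from an adelic open image theorem is a known method; see for example \cite{OS}.

We use the following theorem of Cadoret and Moonen \cite{CM}. Let $S$ be a K3 surface over a number field, and $G$ the Mumford--Tate group of $T(S)_\Q(1)$. Then the image of the Galois representation on $T(S)(1)\otimes\mathbb A_f$ contains an open subgroup of $G(\mathbb A_f)$, where $\mathbb A_f$ is the ring of finite ad\`eles. The same holds for an abelian surface, by passing to its Kummer surface.

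\begin{lem}\label{lem:finite}
Let $X$, $F$, $K$ and $d$ be as in subsection \ref{subsect:count}. There are finitely many pairs $(S_i,g_i)$ of a K3 or abelian surface and an automorphism, and an integer $d'$, with the following property. Let $Z$ be a non-isotropic $F$-invariant surface with $\lambda(F|_Z)=\Lambda$, defined over a field $L$ with $[L:K]\leq d$. Then for some $i$ there is a birational map $\varphi:S_i\dashrightarrow Z$ with $\varphi\circ g_i=F\circ\varphi$, defined over a number field of degree at most $d'$.
\end{lem}

\begin{proof}
Let $S$ be the minimal model of $Z$ and $g$ the induced automorphism. Both are defined over $L$.

(1) We first show that only finitely many $S$ occur up to isomorphism over $\Qb$. We twist all transcendental lattices to weight $0$ and set $V:=T(X)_\Q$. The Hodge structures $V$ and $T(S)_\Q$ are simple and $Z$ is not isotropic, so pull-back identifies them. This identification is compatible with $\Gal(\Qb/L)$.

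Let $G$ be the Mumford--Tate group of $V$ and $\mathsf E$ the field of Hodge endomorphisms of $V$. Then $G(\Q)$ spans the simple algebra $\mathsf A:=\End_{\mathsf E}(V)$. We may assume that at least one $Z$ exists. Applying the theorem of Cadoret and Moonen to it, we see that the image of $\Gal(\Qb/K)$ contains an open subgroup $\prod_l\mathcal G_l$ of $G(\mathbb A_f)$.

The Galois group acts on $\NS(S)$ through a finite group of bounded order. So there is an integer $N$, independent of $Z$, such that for all $\tau\in\Gal(\Qb/K)$ the element $\tau^N$ fixes $L$ and acts trivially on $\NS(S)$. Since $T(S)^\vee/T(S)\cong\NS(S)^\vee/\NS(S)$, we get
$$
(u^N-1)(T(S)^\vee\otimes\Z_l)\subset T(S)\otimes\Z_l\qquad(u\in\mathcal G_l).
$$
The group $G$ is connected and non-trivial, and its $N$-th power map is dominant. Hence the elements $u^N-1$, $u\in G(\Q)$, have the same span as the elements $u-1$. This span is a non-zero two-sided ideal, so it is $\mathsf A$. We choose a basis $u_1^N-1,\dots,u_r^N-1$ of $\mathsf A$. For almost all $l$, all $u_i$ belong to $\mathcal G_l$. For the other $l$, the elements $u^N-1$, $u\in\mathcal G_l$, span $\mathsf A\otimes\Q_l$, because $\mathcal G_l$ is Zariski dense. Thus there is a lattice $\mathfrak a\subset\mathsf A$, independent of $Z$, with
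$$
\mathfrak a\,T(S)^\vee\subset T(S).
$$

Since $\mathfrak a$ contains a positive integer, the discriminant of $T(S)$ is bounded. Shrinking $\mathfrak a$, we may assume that $\Z+\mathfrak a$ is an order. By the Jordan--Zassenhaus theorem, the lattices in $V$ which are stable under this order form finitely many $\mathsf E^\times$-orbits. So there are finitely many possibilities for the integral Hodge structure $T=T(S)$.

For a fixed $T$, the intersection form is a map $T\to T^\vee$ of bounded index, so it has finitely many possible images. Two forms with the same image differ by a self-adjoint unit in the order of Hodge endomorphisms of $T$. They are Hodge isometric if this unit is the square of a self-adjoint unit. By Dirichlet's unit theorem, there are finitely many Hodge isometry classes of $T(S)$. Each class belongs to finitely many K3 or abelian surfaces \cite[sect. 5]{BrM}.

(2) We fix $S$ and show that the automorphisms $g$ with $\lambda(g)=\Lambda$ form finitely many conjugacy classes. If $S$ is abelian, then $g$ has a fixed point, so we may restrict ourselves to automorphisms which fix the origin. Let $P\subset O(\NS(S))$ be the stabilizer of the nef cone. By the Torelli theorems (\cite[Ch. 15]{Hu2}, \cite{Sh}), $\Aut(S)\to P$ has finite kernel and image of finite index.

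The isometry $g^*$ of $\NS(S)$ is semisimple, and it has finitely many possible characteristic polynomials. By \cite[Thm. 6.9]{BH}, these isometries form finitely many conjugacy classes in $O(\NS(S))$. The subgroup which preserves the positive cone is the semidirect product of the Weyl group and $P$, so it retracts onto $P$. Hence there are finitely many conjugacy classes in $P$, and so in $\Aut(S)$.

(3) Let $(S_i,g_i)$ be representatives of the pairs found in (1) and (2). Let $\mathcal C_i$ be the centralizer of $g_i$ in the full automorphism group of $S_i$. It preserves the two rays $\R_{>0}\eta_\pm$, and it acts on $\NS(S_i)$ with finite kernel. (If $S_i$ is abelian, only finitely many translations commute with $g_i$.) So $\mathcal C_i$ is virtually cyclic. In particular it is finitely generated, and its finite subgroups have bounded order.

Let $K_1\supset K$ be a number field over which all $S_i$ and all elements of $\mathcal C_i$ are defined. For an isomorphism $\iota:(S_i,g_i)\to(S,g)$ over $\Qb$, the map $\tau\mapsto\iota^{-1}\circ\tau(\iota)$ is a homomorphism $\Gal(\Qb/LK_1)\to\mathcal C_i$ with finite image. Hence $\iota$ is defined over an extension of $LK_1$ of bounded degree.
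\end{proof}

\end{document}
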